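\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Hy}{\mathbf H}
\newcommand{\Pj}{\mathbf P}
\newcommand{\Sp}{\mathbf S}
\newcommand{\bb}{\mathbf b}
\newcommand{\dev}{\mathsf{dev}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\GL}{\operatorname{GL}}

\title[Divisible convex sets and relative hyperbolicity]{An irreducible nonsymmetric divisible convex set whose group is not relatively hyperbolic}
\author{Claude}
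\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A properly convex domain of real projective space is divisible if a discrete group of projective transformations acts cocompactly on it. Apart from products and symmetric spaces, the known examples are divided by relatively hyperbolic groups, and by work of Benoist this is always the case in dimension at most three. We construct an irreducible nonsymmetric divisible convex set of dimension four whose automorphism group is not relatively hyperbolic. In every dimension $n\geq 4$, we obtain irreducible nonsymmetric examples whose group contains $\Z^{\lceil n/2\rceil}$ and has a Zariski dense member in each of its peripheral structures.
\end{abstract}

\maketitle

\section{Introduction}

A domain $\Omega\subset\Pj(\R^{n+1})$ is \emph{properly convex} if it is convex and bounded in an affine chart. It is \emph{divisible} if a discrete subgroup $\Gamma$ of its projective automorphism group $\Aut(\Omega)$ acts cocompactly on it. It is \emph{irreducible} if the cone over it is not a direct sum of two cones, and \emph{symmetric} if $\Aut(\Omega)$ is reductive and transitive. Divisible convex sets split into irreducible ones, and the symmetric ones are classified. This paper is about how much higher-rank geometry the remaining ones can contain.

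\subsection{The known examples}
Let $\Gamma$ divide an irreducible nonsymmetric convex set $\Omega$. Benoist proved that $\Omega$ is strictly convex if and only if $\Gamma$ is Gromov hyperbolic \cite{Ben1}. In dimension three he also described the non-strictly convex case \cite{Ben4}. There the properly embedded triangles are pairwise disjoint, and they cut the quotient into hyperbolic pieces. In particular, $\Gamma$ is hyperbolic relative to their stabilizers.

Further non-strictly convex examples in low dimensions were built in \cite{Ben4,BDL,CLM,LMR}; their groups are hyperbolic relative to virtually abelian subgroups. Blayac and Viaggi \cite{BV} obtained the first examples in every dimension. These contain a family of disjoint properly embedded cones of codimension one, and the group is hyperbolic relative to the stabilizers of the cones.

Several general results point in the same direction. Bobb \cite{Bobb} extended Benoist's decomposition to simplices of codimension one in any dimension. By theorems of Zimmer \cite{Zim23} and Islam \cite{Isl}, the group $\Gamma$ is always acylindrically hyperbolic. The relatively hyperbolic case has a detailed structure theory, due to Islam--Zimmer \cite{IZ} and Weisman \cite{Wei}. To our knowledge, this case covers all the examples constructed so far, which leads to the following question. Here and below, \emph{relatively hyperbolic} means hyperbolic relative to a finite family of proper subgroups.

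\begin{question}\label{question}
Is every group that divides an irreducible nonsymmetric convex set relatively hyperbolic?
\end{question}

\subsection{Dimension four}
We show that the answer is negative in the first dimension not covered by Benoist's theorem.

\begin{thm}\label{main}
There is an irreducible, nonsymmetric, divisible convex set $\Omega\subset\Pj(\R^5)$ such that no group dividing $\Omega$ is relatively hyperbolic.
\end{thm}

The example is explicit. It covers a closed $4$-manifold $M$ of Euler characteristic $80$. This manifold contains two families of closed totally geodesic hypersurfaces, which are fibered by circles and cross each other along tori. Their lifts are properly embedded cones in $\Omega$, and the union of all these cones is connected.

\subsection{Higher dimensions}
Crossing cones exist in every dimension $n\geq4$. They rule out the kinds of peripheral subgroups met so far, which all virtually preserve a proper subspace.

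\begin{thm}\label{higher}
For every $n\geq 4$, there is an irreducible nonsymmetric convex set $\Omega\subset\Pj(\R^{n+1})$, divided by a group $\Gamma$, such that:
\begin{enumerate}
\item $\Gamma$ contains a free abelian group of rank $\lceil n/2\rceil$;
\item if $\Gamma$ is hyperbolic relative to a family of subgroups, then one of them is Zariski dense in $\PGL(n+1,\R)$.
\end{enumerate}
\end{thm}

We do not settle Question~\ref{question} in dimensions $n\geq5$.

\subsection{Rigidity of divisible domains}
Divisible domains make sense in any flag manifold, and van Limbeek and Zimmer asked when they have to be symmetric \cite{LZ,Zim18}. Chalumeau and Galiay \cite{CG} proved that in the Einstein universe of indefinite signature, every proper divisible domain is a diamond, hence symmetric. Their paper is the starting point of the present one; see \cite{Gal24,Gal26} for other flag manifolds. Their proof rests on incidences in the boundary: the extremal points fall into two families, and any two points of different families lie on a common photon.

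In projective space, incidences in the boundary also force symmetry when there are enough of them. Zimmer \cite{Zim23} proved that an irreducible divisible convex set is symmetric as soon as any two boundary points are joined by a finite chain of segments of the boundary. Our example shows that it is not enough to assume this on a dense invariant subset.

\begin{cor}\label{chains}
The boundary of the domain $\Omega$ of Theorem~\ref{main} has a dense subset, invariant under a group dividing $\Omega$, in which any two points are joined by a finite chain of segments contained in $\partial\Omega$.
\end{cor}

\subsection{Outline of the proof}

\subsubsection{Opening ridges}
We glue copies of a hyperbolic polyhedron along their facets, using maps that fix a facet and multiply its normal vector by a negative number. This is the bulging deformation of \cite{JM,Gol}. If the bulging is strong enough, the holonomy around an acute ridge has real eigenvalues. The ridge can then be replaced by a totally geodesic boundary, along which we double. For disjoint singular loci, this mechanism is due to Blayac and Viaggi \cite{BV}; see also \cite{GT,Kap}. We let the ridges cross orthogonally, so that the local model is a product of planar models.

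\subsubsection{Convexity}
We do not study the image of the developing map directly. We use instead that a closed projective manifold without complete affine lines is properly convex. This criterion comes from Kobayashi's pseudodistance \cite{Kob}, whose conformal counterpart is the main tool of \cite{CG}. The Lorentzian norms of the pieces fit together into a locally concave function, in the spirit of Koszul \cite{Kos}. This function is not strictly concave, but its degenerate directions are explicit, and no line in these directions is complete.

\subsubsection{Connecting the cones}
For Theorem~\ref{main} we need a polytope with so many acute ridges that the cones form a connected set. A family of hyperbolic bitruncated hypercubes has this property, because each of their edges lies in an acute ridge.

\subsection{Organization of the paper}
Section~\ref{prelim} contains the background and the convexity criterion. In Section~\ref{construction} we associate a closed projective manifold with a labelled hyperbolic polyhedron, and in Section~\ref{convexity} we prove that it is properly convex. Theorem~\ref{main} and Corollary~\ref{chains} are proved in Section~\ref{four}, and Theorem~\ref{higher} in Section~\ref{arith}.

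\section{Preliminaries}\label{prelim}

We write $V=\R^{n+1}$, and $\Sp(V)$ for the sphere of rays of $V$. We fix a symmetric bilinear form $\bb$ on $V$ with $n$ positive signs and one negative sign, and we let $\Hy^n$ be one sheet of $\{\bb(x,x)=-1\}$.

\subsection{Divisible convex sets and relatively hyperbolic groups}
We use the following standard results.

\begin{fact}[see \cite{Ben2,BenS}]\label{convexfacts}
Let $\Gamma$ divide a properly convex domain $\Omega\subset\Pj(V)$.
\begin{enumerate}
\item The cone over $\Omega$ is a direct sum of irreducible cones, which $\Gamma$ permutes.
\item If $\Omega$ is irreducible and symmetric and $n\leq 4$, then $\Omega$ is an ellipsoid.
\item If $\Omega$ is irreducible and nonsymmetric, then $\Gamma$ is Zariski dense and $\Aut(\Omega)$ is discrete.
\end{enumerate}
\end{fact}

If a group is hyperbolic relative to a family of subgroups, the conjugates of these subgroups are called \emph{peripheral}.

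\begin{fact}[see \cite{Osin,AAS}]\label{rh}
In such a group, every subgroup isomorphic to $\Z^2$ lies in a peripheral subgroup. Two distinct peripheral subgroups have finite intersection, and an infinite peripheral subgroup is its own normalizer.
\end{fact}

In particular, a peripheral subgroup contains the centralizer of each of its elements of infinite order.

\subsection{A convexity criterion}
By a \emph{projective manifold} we mean a manifold $M$ with a $(\GL(V),\Sp(V))$-structure. A map from an interval to $M$ is \emph{projective} if it has the form $s\mapsto[v+sv']$ in charts. The next proposition is known: it combines work of Kobayashi \cite{Kob} and Wu \cite{Wu}, and relies on Brody's reparametrization argument. We include a proof.

\begin{prop}\label{brody}
Let $M$ be a closed connected projective manifold such that every projective map $\R\to M$ is constant. Then $\dev:\widetilde M\to\Sp(V)$ is a homeomorphism onto a properly convex domain.
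\end{prop}

\begin{proof}
In an affine chart, a projective map has the form $s\mapsto a+sb/(1+ds)$. It follows that a locally uniform limit of projective maps on an open interval is projective, and that the derivatives converge. Fix a Riemannian metric on $M$. We claim that there is a constant $K$ such that every projective map $c:(-1,1)\to M$ satisfies
\begin{equation}\label{schwarz}
(1-|s|)\,|c'(s)|\leq K .
\end{equation}
Otherwise there are projective maps $c_j$, which we may take to be defined on $[-1,1]$, for which the maximum $m_j$ of the left-hand side tends to infinity. Let it be attained at $s_j$. The map $s\mapsto c_j(s_j+s/|c_j'(s_j)|)$ has speed $1$ at $0$, and speed at most $2$ on $[-m_j/2,m_j/2]$. A subsequence converges to a nonconstant projective map $\R\to M$, which proves the claim.

Fix $x\in\widetilde M$, and let $A$ be the set of points joined to $x$ by a projective map defined on a compact interval. This set is open. Let $y_j\in A$ converge to a point $y\neq x$, and let $L_j$ be the spherical length of the developed segment from $x$ to $y_j$. There is $\varepsilon>0$ such that, for large $j$, this segment extends in $\widetilde M$ by a spherical length $\varepsilon$ at both ends. We have $L_j+2\varepsilon<\pi$, since an open half-circle is a projective image of $\R$. Parametrize the extended segment projectively and symmetrically by $(-1,1)$. Then $x$ and $y_j$ have parameters $\pm s_j$, with
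$$s_j=\frac{\tan(L_j/2)}{\tan(L_j/2+\varepsilon)}\leq e^{-2\varepsilon}.$$
By \eqref{schwarz} and the completeness of the lifted metric, a subsequence of these maps converges. Hence $y\in A$, and $A=\widetilde M$.

Any two points of $\widetilde M$ are thus joined by a segment of length less than $\pi$. So $\dev$ is injective and its image is convex. The image contains no open half-circle, so it is properly convex.
\end{proof}

\section{Projective manifolds from labelled polyhedra}\label{construction}

\subsection{Labelled polyhedra}
Let $C\subset\Hy^n$ be a convex polyhedron, that is, a locally finite intersection of closed half-spaces with nonempty interior. Its faces of codimension one and two are its \emph{facets} and \emph{ridges}. Let $\Lambda$ be a discrete group of isometries acting freely and cocompactly on $C$. If $C$ is compact, then $\Lambda$ is trivial.

\begin{definition}\label{labelled}
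A \emph{labelling} of $(C,\Lambda)$ assigns to each facet $F$, in a $\Lambda$-invariant way, a \emph{colour} in $\{1,\dots,k\}$ and a number $\psi_F\in(0,\pi/2)$, so that:
\begin{enumerate}
\item two facets of different colours that meet are orthogonal;
\item no three facets of the same colour have a common point;
\item if two facets $F,F'$ of the same colour meet, their dihedral angle is smaller than $|\psi_F-\psi_{F'}|$.
\end{enumerate}
A ridge $F\cap F'$ as in (3) is called \emph{sharp}. We require that there be a sharp ridge of each colour.
\end{definition}

Fix a labelling. For a facet $F$ with unit normal vector $v_F$, we define $\sigma_F\in\GL(V)$ by
$$\sigma_F(x)=x-(1+\tan^2\psi_F)\,\bb(x,v_F)\,v_F .$$
It fixes $v_F^\perp$ pointwise and multiplies $v_F$ by $-\tan^2\psi_F$.

Let $o\in C$, and let $U_i$ be the span of the normal vectors of the facets of colour $i$ through $o$. We get an orthogonal decomposition
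\begin{equation}\label{split}
V=V_0\oplus U_1\oplus\dots\oplus U_k ,
\end{equation}
where $o\in V_0$ and each $U_i$ is Euclidean of dimension at most two. Near $o$, the polyhedron $C$ is the set of points $w+u_1+\dots+u_k\in\Hy^n$ with $w\in V_0$ and $u_i\in Q_i$. Here $Q_i\subset U_i$ is a point, a half-line or an acute wedge. If $F\ni o$ has colour $i$, then $\sigma_F$ preserves $U_i$ and is the identity on the other summands.

\subsection{Folding maps}
Let $Q\subset U$ be one of the $Q_i\subset U_i$. We define an open convex cone $\widehat E\subset U$, a quotient $E$ of $\widehat E$, and a \emph{folding map} $f:E\to Q$.

If $Q$ is a point, then $\widehat E=E=Q$. If $Q$ is a half-line, corresponding to a facet $F$, then $\widehat E=E=U=Q\cup\sigma_FQ$. In this case $f$ is the identity on $Q$ and $\sigma_F^{-1}$ on $\sigma_FQ$.

Now let $Q$ be a wedge of angle $\theta$. Its sides $\ell,\ell'$ correspond to facets $F,F'$ with labels $\psi>\psi'$. We put $\sigma=\sigma_F$, $\sigma'=\sigma_{F'}$ and $z=\sigma\sigma'^{-1}$.

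\begin{lem}\label{wedge}
There are linear coordinates $(p,t)$ on $U$ and numbers $\lambda>\mu>1$ such that $z(p,t)=(\lambda p,\mu t)$, and such that $(Q\cup\sigma Q)\smallsetminus\{0\}$ is a fundamental domain for the action of $\langle z\rangle$ on the quadrant $\{p>0,\ t>0\}$.
\end{lem}

\begin{proof}
Put $\alpha=\tan^2\psi$ and $\beta=\cot^2\psi'$. On $U$ we have $\det z=\alpha\beta>1$ and $\operatorname{tr}z=(1+\alpha)(1+\beta)\cos^2\theta-\alpha-\beta$. Since $\theta<\psi-\psi'<\pi/2$,
$$\operatorname{tr}z-2\sqrt{\det z}=\frac{\cos^2\theta-\cos^2(\psi-\psi')}{\cos^2\psi\,\sin^2\psi'}>0 .$$
So $z$ has two distinct positive eigenvalues. They lie on the same side of $1$, because $\det(z-1)=(1+\alpha)(1+\beta)\sin^2\theta>0$. Their product exceeds $1$, so both do.

The wedges $Q$ and $\sigma Q$ are acute and lie on opposite sides of $\ell$. Their union is therefore a wedge of angle less than $\pi$, with sides $\ell'$ and $\sigma\ell'=z\ell'$. In particular $\ell'$ is not contained in an eigenline of $z$. So it lies in one of the four open quadrants bounded by the eigenlines. This quadrant also contains $z\ell'$, and the translates of the wedge between $\ell'$ and $z\ell'$ tile it.
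\end{proof}

We set $\widehat E=\{p>0\}$ and $E=\widehat E/\langle z\rangle$. The \emph{core} is the set $\{t=0\}$; it is a ray in $\widehat E$ and a circle in $E$. Let $\iota(p,t)=(p,-t)$. We define $f$ to be the $\langle z,\iota\rangle$-invariant map which is the identity on $Q$, equals $\sigma^{-1}$ on $\sigma Q$, and vanishes on the core. The complement of the core in $E$ thus consists of two copies of the double of $Q\smallsetminus\{0\}$.

In all three cases we put $\rho=\sqrt{\bb(f,f)}$, and we also regard $\rho$ as a function on $\widehat E$.

\begin{lem}\label{rho}
The map $f:E\to Q$ is continuous and proper. The function $\rho^2$ is convex on $\widehat E$. If it is affine on a nontrivial segment, then $Q$ is a wedge and the segment lies in the core.
\end{lem}

\begin{proof}
Only the case of a wedge needs an argument. Let $\kappa=\log\mu/\log\lambda\in(0,1)$. The map $(p,t)\mapsto(\log p,\,tp^{-\kappa})$ identifies $E$ with $(\R/\Z\log\lambda)\times\R$. Off the core, the functions $\rho$ and $|tp^{-\kappa}|^{1/(1-\kappa)}$ are continuous, positive, $\langle z,\iota\rangle$-invariant and homogeneous of degree one. Their ratio is therefore bounded above and below. This proves the first assertion.

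On each wedge of the tiling of the quadrant, $\rho^2$ is a positive definite quadratic form. It is of class $C^1$ across $\ell$: in orthonormal coordinates $(x,y)$ with $\ell\subset\{y=0\}$, it equals $x^2+y^2$ on one side and $x^2+y^2\cot^4\psi$ on the other. The same holds across $\ell'$, where the neighbour of $Q$ is $z^{-1}\sigma Q=\sigma'Q$. Hence $\rho^2$ is strictly convex on the open quadrant.

By continuity it is convex on $\{p>0,\ t\geq0\}$. It is nonnegative there and vanishes for $t=0$, so it is nondecreasing in $t$. Its even extension to $\widehat E$ is therefore convex.
\end{proof}

\subsection{The manifold}\label{manifold}
Let $N=\Lambda\backslash C$, a compact manifold with corners. Let $R_i\subset N$ be the union of the images of the sharp ridges of colour $i$. These ridges are pairwise disjoint. The two facets containing such a ridge are distinguished by their labels, and the other facets that meet it are orthogonal to both. So each component $R$ of $R_i$ has a neighbourhood
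$$R\times\{u\in Q\mid \bb(u,u)<\varepsilon^2\},\qquad (r,u)\longmapsto\sqrt{1+\bb(u,u)}\;r+u ,$$
where $Q$ is a wedge.

Let $X_i=N^+\cup N^-$ be the double of $N$ along its facets of colour $i$. Take two copies of $X_i\smallsetminus R_i$, and attach to them the space $R\times\{e\in E\mid\rho(e)<\varepsilon\}$ for each component $R$. The parts $t>0$ and $t<0$ are identified, by means of $f$, with the punctured neighbourhoods of $R$ in the first and second copy. In this identification the translates of $Q$ go to $N^+$ and those of $\sigma Q$ go to $N^-$. By Lemma~\ref{rho}, the result is a compact Hausdorff space $M_i$ with a continuous map to $N$. We define $M$ as the fibre product
$$M=M_1\times_N\dots\times_NM_k,\qquad \pi:M\longrightarrow N .$$
It is compact and Hausdorff. The preimage of the interior of $N$ is dense, and consists of $4^k$ copies of this interior. One passes from any copy to any other by crossing facets and cores, so $M$ is connected.

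Let $o\in C$, and consider the decomposition \eqref{split}. Over a small neighbourhood of the image of $o$, the space $M_i$ is a disjoint union of copies of the space obtained by replacing the coordinate $u_i\in Q_i$ with a coordinate $e_i\in E_i$ such that $f(e_i)=u_i$. In $M$, all these replacements are made at once. So $M$ is covered by open subsets of the spaces
\begin{equation}\label{model}
\Big\{(w,e_1,\dots,e_k)\in V_0\times E_1\times\dots\times E_k\ \Big|\ \bb(w,w)+\sum_i\rho(e_i)^2=-1\Big\},
\end{equation}
with $w$ in the future cone, on which $\pi$ is given by $w+\sum_i f(e_i)$. Lifting each $e_i$ locally to $\widehat E_i\subset U_i$, we obtain \emph{charts}
$$(w,e_1,\dots,e_k)\longmapsto w+e_1+\dots+e_k\in V .$$
They take their values in the level set $\{h=1\}$ of the function
\begin{equation}\label{h}
h(w+e_1+\dots+e_k)=\Big(-\bb(w,w)-\sum_i\rho(e_i)^2\Big)^{1/2}.
\end{equation}
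This function is continuous and homogeneous of degree one on an open cone of $V$. So the charts induce homeomorphisms onto open subsets of $\Sp(V)$.

\begin{lem}\label{atlas}
The changes of charts are locally given by elements of $\GL(V)$. Hence $M$ is a closed projective manifold, and its developing map lifts to a map $D:\widetilde M\to V\smallsetminus\{0\}$ which is locally a chart followed by a linear map.
\end{lem}

\begin{proof}
Replacing $o$ with a $\Lambda$-translate changes the charts by an element of $\Lambda$. Changing the lift of $e_i$ changes them by a power of the element $z$ acting on $U_i$. It remains to compare the charts at $o$ with those at a nearby point $o'$. We have $U_i'\subset U_i$ for each $i$, and we can treat one colour at a time. If $U_i'=U_i$, there is nothing to do.

Otherwise $f(e_i)\neq0$. If $f(e_i)$ is interior to $Q_i$, then $f$ is linear near $e_i$, and it is the required change of coordinates. The remaining case is that $Q_i$ is a wedge and $f(e_i)$ lies on one of its sides, corresponding to a facet $F$. After applying an element of $\langle z,\iota\rangle$, we may assume that $e_i$ lies on this side. The two wedges at $e_i$ are then $Q_i$ and $\sigma_FQ_i$, on which $f$ is the identity and $\sigma_F^{-1}$. This is the product of a line with the model for the single facet $F$.
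\end{proof}

\section{Convexity and walls}\label{convexity}

\subsection{Absence of complete lines}

\begin{thm}\label{convex}
For every labelled polyhedron, the developing map of $M$ is a homeomorphism onto a properly convex domain.
\end{thm}

\begin{proof}
We first show that the function \eqref{h} is concave. Put $r=(\sum_i\rho(e_i)^2)^{1/2}$. This function is nonnegative and homogeneous of degree one, and its square is convex by Lemma~\ref{rho}. So $r$ is convex. We have $h=\|(w,r)\|$, where $\|(w,r)\|=(-\bb(w,w)-r^2)^{1/2}$ is the Lorentzian norm on the future cone of $V_0\oplus\R$. Let $x_0,x_1$ be two points with midpoint $x$, and denote the corresponding data by $(w_0,r_0)$, $(w_1,r_1)$ and $(w,r)$. The reverse triangle inequality gives
\begin{equation}\label{concave}
h(x)=\|(w,r)\|\ \geq\ \Big\|\Big(w,\frac{r_0+r_1}2\Big)\Big\|\ \geq\ \frac{h(x_0)+h(x_1)}2 .
\end{equation}
The last inequality is an equality only if $(w_0,r_0)$ and $(w_1,r_1)$ are proportional.

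By Proposition~\ref{brody}, it is enough to rule out a nonconstant projective map $c:\R\to M$. Let $\tilde c$ be a lift of such a map. There are independent vectors $v,v'$ and a positive function $\eta$ such that
$$v+sv'=\eta(s)\,D(\tilde c(s))\qquad\text{for all }s\in\R .$$
By Lemma~\ref{atlas}, the function $\eta$ is locally the restriction of some function \eqref{h} to an affine line. It is thus concave and positive on $\R$, hence constant. We may assume that $\eta=1$.

In a chart around $c(0)$, the curve $c$ is then an affine map $s\mapsto w(s)+\sum_ie_i(s)$ along which $h=1$. By the equality case in \eqref{concave}, both $w$ and $r$ are constant. The convex functions $\rho(e_i(s))^2$ have a constant sum, so each is affine. By Lemma~\ref{rho}, each $e_i(s)$ is either constant or of the form $(p_i+sp_i',0)$ with $p_i'\neq0$. The second case occurs for at least one index.

These formulas define a projective map to $M$ on the largest interval $J$ on which all the $p_i+sp'_i$ are positive. Its image lies in a compact torus of \eqref{model}, a product of core circles, and it agrees with $c$ on $J$. The interval $J$ has a finite endpoint, at which some $p_i+sp_i'$ tends to $0$. There the curve winds infinitely many times around the $i$-th core circle, so it has no limit. This contradicts the continuity of $c$.
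\end{proof}

From now on we write $M=\Gamma\backslash\Omega$, with $\Omega\subset\Pj(V)$ properly convex and $\Gamma<\PGL(V)$.

\subsection{Walls}
The set $S_i=\pi^{-1}(R_i)$ has equation $t_i=0$ in the charts, so it is a closed totally geodesic hypersurface of $M$. It is fibered by oriented circles, obtained by letting $e_i$ run through the core and fixing the other coordinates.

A \emph{wall} is a connected component $W$ of the preimage of some $S_i$ in $\Omega$. It is the intersection of $\Omega$ with a hyperplane, and the family of walls is locally finite. Lifting the circle through a point of $W$ defines an element $z_W\in\Gamma$, which by continuity does not depend on the point. We have $z_{\gamma W}=\gamma z_W\gamma^{-1}$ for all $\gamma\in\Gamma$. In a chart, $z_W$ acts on $U_i$ as in Lemma~\ref{wedge}, and as the identity on the other summands of \eqref{split}.

\begin{lem}\label{walls}
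\begin{enumerate}
\item If distinct walls $W_1,\dots,W_m$ have a common point, then the elements $z_{W_1},\dots,z_{W_m}$ generate a free abelian group of rank $m$.
\item The closure of a wall is the convex hull of a point and a convex set of dimension $n-2$, both contained in $\partial\Omega$.
\item Up to conjugation, $\Gamma$ contains $\Lambda$, together with the element $z_R=\sigma_F\sigma_{F'}^{-1}$ for every sharp ridge $R=F\cap F'$ of $C$, where $\psi_F>\psi_{F'}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The walls have distinct colours. So the $z_{W_j}$ act on distinct summands $U_i$, and they all act trivially on $V_0\neq0$.

(2) The linear span of $W$ splits as $A\oplus\R v$, where $z_W$ is the identity on $A$ and $z_Wv=\lambda v$. As $z_W$ fixes no point of $\Omega$, the cone over $W$ lies on one side of $A$, say the side of $v$. If it contains $a+sv$ with $a\in A$, then iterating $z_W^{\pm1}$ shows that its closure contains $a$ and $v$. This closure is therefore the sum of $\R_{\geq0}\,v$ and a convex cone of $A$.

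(3) The complement in $C$ of the sharp ridges is convex. Its quotient by $\Lambda$ embeds in $M$, by choosing $N^+$ in the first copy of $X_i\smallsetminus R_i$ for each $i$. Along this subset we can take the charts with $e_i=u_i\in Q_i$, which restrict to the inclusion of $C$ in $V$. Normalize the developing map accordingly. Then the holonomy of this subset is $\Lambda$, and that of a core circle over $R$ is $z_R$.
\end{proof}

\section{Proof of the main theorem}\label{four}

\subsection{A criterion for the failure of relative hyperbolicity}

\begin{prop}\label{connected}
Let $C$ be a compact labelled polyhedron with $k\geq2$ colours. Assume that the union $\Sigma$ of its sharp ridges is connected and meets every facet. Then the union of the walls of $\Omega$ is connected, and $\Gamma$ is not relatively hyperbolic.
\end{prop}

\begin{proof}
Let $\mathcal W$ be the union of the walls, and let $\tilde\pi:\Omega\to C$ be the lift of $\pi$. A \emph{tile} is a component of the preimage of the interior of $C$. Each tile is mapped homeomorphically onto this interior, and the union of the tiles is dense.

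Let $B\subset C$ be a small ball centred at a point $o\in\Sigma$, and let $O$ be a component of $\tilde\pi^{-1}(B)$. Write $w'$ for the component of $w$ orthogonal to $o$. By \eqref{model} and Lemma~\ref{walls}(1), the set $O$ is identified with the convex set
$$\Big\{(w',e_1,\dots,e_k)\ \Big|\ e_i\in\widehat E_i,\ \ \bb(w',w')+\sum_i\rho(e_i)^2<\varepsilon^2\Big\}.$$
In it, $\mathcal W$ is a nonempty union of hyperplane sections $\{t_i=0\}$ with a common point. So $O$ meets exactly one component of $\mathcal W$.

If $T$ is a tile, then $T\cap\tilde\pi^{-1}(B)$ is connected, so it lies in a single such set $O$. Let $\mathcal W(T,o)$ be the component of $\mathcal W$ that meets $O$. It is locally constant as a function of $o\in\Sigma$. Since $\Sigma$ is connected, it does not depend on $o$, and we denote it by $\mathcal W(T)$.

Suppose that two tiles $T,T'$ are adjacent at a point lying over the interior of a facet $F$. Then they are adjacent over the whole interior of $F$. So they meet the same set $O$ over a point of $F\cap\Sigma$, and $\mathcal W(T)=\mathcal W(T')$.

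It follows that every point of $\Omega$ has a neighbourhood in which all tiles give the same component. For a point of $\mathcal W$, take a set $O$. Around any other point the tiles are arranged as orthants, so they are linked by adjacencies over facets. Since $\Omega$ is connected, $\mathcal W(T)$ does not depend on $T$. Every component of $\mathcal W$ is of the form $\mathcal W(T)$, so $\mathcal W$ is connected.

We conclude by a commutation argument of the kind used in \cite{AAS}. Suppose that $\Gamma$ is hyperbolic relative to a family of subgroups. Any two walls are joined by a finite chain of walls in which consecutive ones meet. Since $k\geq2$, each wall meets another one. By Lemma~\ref{walls}(1) and Fact~\ref{rh}, each $z_W$ lies in a unique peripheral subgroup, and this subgroup is the same for two walls that meet. So a single peripheral subgroup $\Pi$ contains all the $z_W$. These elements form a set invariant under conjugation, so $\Pi$ is normal. By Fact~\ref{rh}, we get $\Pi=\Gamma$.
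\end{proof}

\subsection{The bitruncated hypercube}
Let $n=4$ and $\bb=-x_0^2+x_1^2+\dots+x_4^2$. We identify $\Hy^4$ with the unit ball of the affine chart $\{x_0=1\}$. For $2<\tau<3$, consider the polytope
$$P=\frac1{\sqrt\tau}\,\Big\{x\in\R^4\ \Big|\ \max_j|x_j|\leq1,\ \ \sum_j|x_j|\leq\tau\Big\}.$$
As $\tau\to2$ it converges to the ideal right-angled $24$-cell; other deformations of the $24$-cell are studied in \cite{KS}. The vertices of $P$ are obtained from
$$o=\tau^{-1/2}\,(1,\,1,\,\tau-2,\,0)$$
by permuting the coordinates and changing their signs. Since $2+(\tau-2)^2<\tau$, they lie in the unit ball. So $P$ is a compact polytope of $\Hy^4$.

It has $8$ facets $A_{\pm j}$, with outward normal vectors $(1;\pm\sqrt\tau\,\mathbf e_j)$, to which we give colour $1$. It has $16$ facets $B_\epsilon$, with outward normal vectors $(\sqrt\tau;\epsilon)$ for $\epsilon\in\{\pm1\}^4$, to which we give colour $2$. The vertex $o$ lies on exactly four facets:
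$$A_{+1},\qquad A_{+2},\qquad B_{(+,+,+,+)},\qquad B_{(+,+,+,-)} .$$
Facets with a common point have a common vertex, so all incidences and angles can be read at $o$. No three facets of the same colour meet. Two facets of different colours that meet are orthogonal. Two facets $A_{\pm j},A_{\pm j'}$ meet only if $j\neq j'$, and two facets $B_\epsilon,B_{\epsilon'}$ meet only if $\epsilon$ and $\epsilon'$ differ in one sign. The corresponding dihedral angles $\theta_A,\theta_B$ satisfy
$$\cos\theta_A=\frac1{\tau-1},\qquad\cos\theta_B=\frac{\tau-2}{4-\tau}>0 .$$

Fix $\tau$ so close to $2$ that $\theta_A<\pi/10$, and then $\delta>0$ such that $\theta_B<\pi/2-2\delta$. We set
$$\psi_{A_{\pm j}}=\frac{j\pi}{10},\qquad
\psi_{B_\epsilon}=\begin{cases}\delta&\text{if }\epsilon_1\epsilon_2\epsilon_3\epsilon_4=1,\\ \pi/2-\delta&\text{otherwise.}\end{cases}$$
This is a labelling of $P$. Let $M=\Gamma\backslash\Omega$ be the closed manifold given by Theorem~\ref{convex}.

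\begin{lem}\label{euler}
The Euler characteristic of $M$ is $80$.
\end{lem}

\begin{proof}
The $S_i$ are closed $3$-manifolds and $S_1\cap S_2$ is a union of tori, so $\chi(S_1\cup S_2)=0$. An edge of $P$ lies on three facets, two of which have the same colour. So every edge lies in a sharp ridge. The open faces outside the sharp ridges are therefore the interior of $P$, the $24$ facets, and the $8\cdot8=64$ ridges $A_{\pm j}\cap B_\epsilon$ with $\epsilon_j=\pm1$. Their preimages consist of $16$, $8$ and $4$ open cells respectively. By additivity of the Euler characteristic with compact supports,
$$\chi(M)=16-8\cdot24+4\cdot64=80.\qedhere$$
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The union of the sharp ridges of $P$ contains the $1$-skeleton, so it is connected and meets every facet. By Proposition~\ref{connected}, the group $\Gamma$ is not relatively hyperbolic.

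Suppose that $\Omega$ is reducible. By Fact~\ref{convexfacts}(1), a subgroup $\Gamma'$ of finite index preserves both summands of a splitting $V=V_1\oplus V_2$ along which the cone over $\Omega$ is a direct sum. The flow that dilates $V_1$ and fixes $V_2$ preserves $\Omega$, has no fixed point in $\Omega$, and commutes with $\Gamma'$. So $\chi(\Gamma'\backslash\Omega)=0$, which contradicts Lemma~\ref{euler}. Hence $\Omega$ is irreducible.

Since $\Gamma$ contains $\Z^2$, the domain $\Omega$ is not an ellipsoid. By Fact~\ref{convexfacts}, it is nonsymmetric and $\Aut(\Omega)$ is discrete. Finally, every group dividing $\Omega$ is quasi-isometric to $\Gamma$, and relative hyperbolicity is invariant under quasi-isometries by a theorem of Dru\c tu \cite{Dru}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{chains}]
Let $Z\subset\partial\Omega$ be the union of the boundaries of the walls. It is $\Gamma$-invariant. By Lemma~\ref{walls}(2), any two points in the boundary of one wall are joined by a finite chain of segments of that boundary. If two walls meet, so do their boundaries. By Proposition~\ref{connected}, any two points of $Z$ are therefore joined by such a chain.

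Since $\Gamma$ acts irreducibly on $V$, the closed invariant set $\overline Z$ contains the attracting fixed point of every proximal element of $\Gamma$. For an irreducible nonsymmetric divisible convex set, these points are dense in the boundary, by a theorem of Blayac \cite{Bla}. So $Z$ is dense.
\end{proof}

\section{Examples in every dimension}\label{arith}

In this section we prove Theorem~\ref{higher}. For $n=4$ it follows from Section~\ref{four} and Fact~\ref{convexfacts}(3). We assume that $n\geq5$, and we put $k=\lfloor(n-1)/2\rfloor$. Thus $k\geq2$, $2k<n$ and $k+1=\lceil n/2\rceil$.

\subsection{An arithmetic labelled polyhedron}
We use congruence conditions to control an arrangement of hyperplanes, following a method that goes back to Millson \cite{Mil} and Gromov--Thurston \cite{GT}.

Let $\omega=2\cos(\pi/5)$, $\mathcal O=\Z[\omega]$ and $L=\mathcal O^{n+1}\subset V$. We take for $\bb$ the orthogonal sum of $k$ blocks $\left(\begin{smallmatrix}2&-\omega\\-\omega&2\end{smallmatrix}\right)$, of the identity matrix of size $n-2k$, and of $(-\omega)$. Its Galois conjugate is positive definite. So the isometries of $\Hy^n$ that preserve $L$ form a cocompact lattice (see \cite{Mor}). Those acting trivially on $L/5L$ form a torsion-free subgroup $\Delta$ of finite index.

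The $i$-th block contains a regular decagon $\Phi_i\subset L$ of vectors with $\bb(v,v)=2$, namely the root system of the dihedral group of order $10$. Any two nonproportional vectors of $\Phi_i$ form an $\mathcal O$-basis of the block, because $\sin(2\pi/5)/\sin(\pi/5)=\omega$ is a unit. Let $\Phi=\bigcup_i\Phi_i$; its elements are distinct modulo $5L$. We define
$$\mathcal R=\{v\in L\mid\bb(v,v)=2\ \text{ and }\ v\equiv\bar v\bmod 5L\ \text{ for some }\bar v\in\Phi\}.$$
The \emph{colour} of $v\in\mathcal R$ is the index $i$ such that $\bar v\in\Phi_i$. The hyperplanes $v^\perp$, for $v\in\mathcal R$, form a $\Delta$-invariant arrangement in $\Hy^n$. It is locally finite, because the vectors $v$ whose hyperplane meets a given compact set are bounded under both real embeddings. For $x\in\Hy^n$, we put $\mathcal R_x=\mathcal R\cap x^\perp$.

\begin{lem}\label{congruence}
The map $v\mapsto\bar v$ preserves $\bb$ on $\mathcal R_x$, and is thus injective on it. The set of vectors of colour $i$ in $\mathcal R_x$ is empty, a pair $\{\pm v\}$, or a regular decagon.
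\end{lem}

\begin{proof}
Let $v,v'\in\mathcal R_x$. The number $\bb(v,v')-\bb(\bar v,\bar v')$ lies in $5\mathcal O$. By the Cauchy--Schwarz inequality, both of its conjugates have absolute value at most $4$. Its norm is a multiple of $25$ of absolute value at most $16$, so it vanishes.

If $v,v'$ have colour $i$ and are not proportional, then every element of $\Phi_i$ can be written $a\bar v+a'\bar v'$ with $a,a'\in\mathcal O$. It is the image of $av+a'v'\in\mathcal R_x$.
\end{proof}

If $\mathcal R_x$ has the maximal cardinality $10k$, then no other hyperplane of the arrangement meets the subspace $\Hy^n\cap\mathcal R_x^\perp$, which has dimension $n-2k$. This applies to $Y_0=\Hy^n\cap\Phi^\perp$. Let $C$ be the closure of a chamber of the arrangement having $Y_0$ as a face, and let $\Lambda$ be its stabilizer in $\Delta$. By local finiteness, $\Lambda$ acts cocompactly on $C$. Likewise, the stabilizer $\Lambda_Y<\Lambda$ of any face $Y$ acts cocompactly on $Y$.

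We give each facet of $C$ the colour of its normal vectors $\pm v\in\mathcal R$. The decagon $\Phi_i$ spans five lines. We label them in cyclic order by
$$5^\circ,\quad 45^\circ,\quad 5^\circ,\quad 45^\circ,\quad 85^\circ,$$
and we let $\psi_F$ be the label of the line $\R\bar v$. By Lemma~\ref{congruence}, conditions (1) and (2) of Definition~\ref{labelled} hold. Two facets of the same colour that meet make an angle of $36^\circ$ and correspond to consecutive lines, so condition (3) holds as well. Let $M=\Gamma\backslash\Omega$ be the resulting manifold, normalized as in Lemma~\ref{walls}(3).

\begin{lem}\label{dense}
Let $Y$ be a face of $C$ that strictly contains $Y_0$, and let $V_Y$ be its linear span. Then the Lie algebra of the Zariski closure of $\Lambda_Y$ contains $\mathfrak{so}(V_Y)$.
\end{lem}

\begin{proof}
Suppose first that $\dim Y=n-2k+1$. Each boundary point of $Y$ lies on $2k$ facets of $C$. So $Y$ is bounded by complete subspaces of dimension $n-2k\geq1$. It is not a half-space, since $\Lambda_Y$ acts cocompactly on it. Hence it has at least two boundary components, and its ideal boundary spans $V_Y$.

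In general, $V_Y$ is spanned by the faces of dimension $n-2k+1$ lying between $Y_0$ and $Y$, so the same conclusion holds. The ideal boundary of $Y$ is the limit set of $\Lambda_Y$. For $m\geq2$, the Zariski closure of a discrete group of isometries of $\Hy^m$ whose limit set spans $\R^{m+1}$ contains $\operatorname{SO}_0(m,1)$ \cite{ChG}. Finally, $\Lambda_Y$ acts trivially on $V_Y^\perp$, because the facets containing $Y$ are distinguished by their colours and labels.
\end{proof}

\subsection{Proof of Theorem~\ref{higher}}
Let $U_i$ be the span of $\Phi_i$, let $Y_i$ be the sharp ridge of colour $i$ containing $Y_0$, and put $z_i=z_{Y_i}$. The group $\Lambda_{Y_0}$ acts cocompactly on $Y_0$, so it contains an element of infinite order. This element is trivial on $U_1\oplus\dots\oplus U_k$. Together with $z_1,\dots,z_k$, it generates a free abelian group of rank $k+1$. This proves (1).

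Let $H<\Gamma$ be generated by $\Lambda_{Y_1}$, $\Lambda_{Y_2}$ and $z_1$, and let $\mathfrak h\subset\mathfrak{sl}(V)$ be the Lie algebra of its Zariski closure. By Lemma~\ref{dense}, it contains $\mathfrak{so}(U_1^\perp)$ and $\mathfrak{so}(U_2^\perp)$. These two subalgebras generate $\mathfrak{so}(V)=\bigwedge^2V$. Indeed, if $u_i\in U_i$ and $o\in Y_0$, then $[o\wedge u_1,o\wedge u_2]=\pm\,u_1\wedge u_2$.

The element $z_1$ has eigenvalues $\lambda>\mu>1=\dots=1$, so it is not a multiple of an isometry of $\bb$. Hence it does not normalize $\mathfrak{so}(V)$. As $\mathfrak{so}(V)$ is a maximal subalgebra of $\mathfrak{sl}(V)$, we get $\mathfrak h=\mathfrak{sl}(V)$. Thus $H$ and $\Gamma$ are Zariski dense. By Fact~\ref{convexfacts}(1), the domain $\Omega$ is irreducible. The Lie algebra of $\Aut(\Omega)$ is normalized by $\Gamma$, so it is a proper ideal of $\mathfrak{sl}(V)$. It therefore vanishes, and $\Omega$ is nonsymmetric.

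Suppose finally that $\Gamma$ is hyperbolic relative to a family of subgroups. By Fact~\ref{rh}, some peripheral subgroup contains $\langle z_1,z_2\rangle\simeq\Z^2$, and hence the centralizers of $z_1$ and $z_2$. Since $\Lambda_{Y_i}$ commutes with $z_i$, this peripheral subgroup contains $H$. This proves (2).\qed

\begin{thebibliography}{AAS07}

\bibitem[AAS07]{AAS} J.~W. Anderson, J.~Aramayona and K.~J. Shackleton, \emph{An obstruction to the strong relative hyperbolicity of a group}, J. Group Theory 10 (2007).

\bibitem[BDL18]{BDL} S.~Ballas, J.~Danciger and G.-S. Lee, \emph{Convex projective structures on nonhyperbolic three-manifolds}, Geom. Topol. 22 (2018).

\bibitem[Ben03]{Ben2} Y.~Benoist, \emph{Convexes divisibles II}, Duke Math. J. 120 (2003).

\bibitem[Ben04]{Ben1} Y.~Benoist, \emph{Convexes divisibles I}, in Algebraic groups and arithmetic, Tata Inst. Fund. Res., 2004.

\bibitem[Ben06]{Ben4} Y.~Benoist, \emph{Convexes divisibles IV}, Invent. Math. 164 (2006).

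\bibitem[Ben08]{BenS} Y.~Benoist, \emph{A survey on divisible convex sets}, in Geometry, analysis and topology of discrete groups, Int. Press, 2008.

\bibitem[Bla24]{Bla} P.-L. Blayac, \emph{The boundary of rank-one divisible convex sets}, Bull. Soc. Math. France 152 (2024).

\bibitem[BV23]{BV} P.-L. Blayac and G.~Viaggi, \emph{Divisible convex sets with properly embedded cones}, arXiv:2302.07177.

\bibitem[Bob21]{Bobb} M.~Bobb, \emph{Codimension-1 simplices in divisible convex domains}, Geom. Topol. 25 (2021).

\bibitem[CG24]{CG} A.~Chalumeau and B.~Galiay, \emph{Proper almost-homogeneous domains of the Einstein universe}, arXiv:2407.18577.

\bibitem[ChG74]{ChG} S.~S. Chen and L.~Greenberg, \emph{Hyperbolic spaces}, in Contributions to analysis, Academic Press, 1974.

\bibitem[CLM20]{CLM} S.~Choi, G.-S. Lee and L.~Marquis, \emph{Convex projective generalized Dehn filling}, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020).

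\bibitem[Dru09]{Dru} C.~Dru\c tu, \emph{Relatively hyperbolic groups: geometry and quasi-isometric invariance}, Comment. Math. Helv. 84 (2009).

\bibitem[Gal24]{Gal24} B.~Galiay, \emph{Rigidity of proper almost-homogeneous domains in positive flag manifolds}, arXiv:2407.18747.

\bibitem[Gal26]{Gal26} B.~Galiay, \emph{Metric properties of domains in real-type Nagano spaces}, arXiv:2605.29320.

\bibitem[Gol90]{Gol} W.~M. Goldman, \emph{Convex real projective structures on compact surfaces}, J. Differential Geom. 31 (1990).

\bibitem[GT87]{GT} M.~Gromov and W.~Thurston, \emph{Pinching constants for hyperbolic manifolds}, Invent. Math. 89 (1987).

\bibitem[Isl25]{Isl} M.~Islam, \emph{Rank-one Hilbert geometries}, Geom. Topol. 29 (2025).

\bibitem[IZ23]{IZ} M.~Islam and A.~Zimmer, \emph{Convex cocompact actions of relatively hyperbolic groups}, Geom. Topol. 27 (2023).

\bibitem[JM87]{JM} D.~Johnson and J.~J. Millson, \emph{Deformation spaces associated to compact hyperbolic manifolds}, in Discrete groups in geometry and analysis, Birkh\"auser, 1987.

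\bibitem[Kap07]{Kap} M.~Kapovich, \emph{Convex projective structures on Gromov--Thurston manifolds}, Geom. Topol. 11 (2007).

\bibitem[KS10]{KS} S.~Kerckhoff and P.~Storm, \emph{From the hyperbolic 24-cell to the cuboctahedron}, Geom. Topol. 14 (2010).

\bibitem[Kob77]{Kob} S.~Kobayashi, \emph{Intrinsic distances associated with flat affine or projective structures}, J. Fac. Sci. Univ. Tokyo 24 (1977).

\bibitem[Kos68]{Kos} J.-L. Koszul, \emph{D\'eformations de connexions localement plates}, Ann. Inst. Fourier 18 (1968).

\bibitem[LMR22]{LMR} G.-S. Lee, L.~Marquis and S.~Riolo, \emph{A small closed convex projective 4-manifold via Dehn filling}, Publ. Mat. 66 (2022).

\bibitem[LZ19]{LZ} W.~van Limbeek and A.~Zimmer, \emph{Rigidity of convex divisible domains in flag manifolds}, Geom. Topol. 23 (2019).

\bibitem[Mil76]{Mil} J.~J. Millson, \emph{On the first Betti number of a constant negatively curved manifold}, Ann. of Math. 104 (1976).

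\bibitem[Mor15]{Mor} D.~W. Morris, \emph{Introduction to arithmetic groups}, Deductive Press, 2015.

\bibitem[Osi06]{Osin} D.~Osin, \emph{Relatively hyperbolic groups: intrinsic geometry, algebraic properties, and algorithmic problems}, Mem. Amer. Math. Soc. 179 (2006).

\bibitem[Wei23]{Wei} T.~Weisman, \emph{Dynamical properties of convex cocompact actions in projective space}, J. Topol. 16 (2023).

\bibitem[Wu81]{Wu} H.~Wu, \emph{Some theorems on projective hyperbolicity}, J. Math. Soc. Japan 33 (1981).

\bibitem[Zim18]{Zim18} A.~Zimmer, \emph{Proper quasi-homogeneous domains in flag manifolds and geometric structures}, Ann. Inst. Fourier 68 (2018).

\bibitem[Zim23]{Zim23} A.~Zimmer, \emph{A higher-rank rigidity theorem for convex real projective manifolds}, Geom. Topol. 27 (2023).

\end{thebibliography}

\end{document}
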